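# Attainable profiles for genuinely nonlinear $2\times2$ systems of conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a strictly hyperbolic, genuinely nonlinear system of two conservation laws, with the initial datum regarded as a control. We study the profiles reached at time $T>0$ by entropy solutions of small total variation. For isentropic gas dynamics these profiles need not satisfy Oleĭnik's inequality. We show that they satisfy a different inequality, which involves only the final profile: on every interval, the rarefaction in excess of Oleĭnik's bound is controlled by the cubes of the nearby jumps. We prove a converse which matches this condition up to constants and a term of ninth order. For the velocity of the gas the extra term disappears, and the attainable profiles are characterized, up to the value of $K$, by
$$\Big(Dv-\frac{K}{|I|}\,dx\Big)^+(I)\le K\sum_{y\in 3I}|v(y+)-v(y-)|^3\qquad\text{for all intervals with }|I|\le T .$$
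The same inequality describes the velocities attainable from a constant state by boundary controls.

## Introduction

Consider the Cauchy problem for a strictly hyperbolic system of two conservation laws
$$u_t+f(u)_x=0,\qquad u(\cdot,0)=\bar u,\qquad x\in\mathbb R,\ t\ge0. \tag{0.1}$$
We treat $\bar u$ as a control and ask which profiles the entropy solution can take at a given time $T$.

For a scalar equation with convex flux, the answer is given by one-sided Lipschitz inequalities of Oleĭnik type [4, 16]. Ancona and Chiri [2] carried this description over to fluxes with a spatial discontinuity (see also [1]), and Ancona and Talamini [5] completed it. These results depend on the fact that no rarefaction fan is born in the interior at a positive time. The same is true for Temple systems, where Ancona and Coclite [3] placed the attainable set between two sets defined by Oleĭnik inequalities with different constants. Some triangular systems are treated in [6].

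For gas dynamics this fact fails. Two merging shocks produce a centred rarefaction of the other family, so an attainable profile can have arbitrarily steep positive slopes. Two kinds of results are available in this case.

- The decay estimates of Glimm and Lax [18], Bressan and Colombo [11], and Bressan and Yang [13] (see also [7]) bound the positive waves up to the amount of interaction that took place in the past. This remainder is not expressed in terms of the target.
- Glass [17] proved that, with boundary controls, suitable Oleĭnik-type conditions on the target are sufficient for the isentropic Euler equations. They are not necessary.

Bressan and Coclite [9] analysed the systems in which merging shocks produce a shock. Oleĭnik's estimate holds there, but gas dynamics is excluded. To our knowledge, no matching necessary and sufficient conditions were known for any system that creates centred rarefactions. The attainable set of general systems is mentioned as an open direction in [5].

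In this paper we show that the missing information is recorded in the jumps of the final profile. A shock of strength $s$ present at time $T$ accounts for an amount of order $s^3$ of steep rarefaction of the other family. At distance $d$ behind the shock, this rarefaction may have slope of order $1/d$. To leading order, no other violation of Oleĭnik's inequality is possible. More precisely:

- For every genuinely nonlinear $2\times2$ system we prove an Oleĭnik inequality whose remainder depends only on the nearby jumps of the same profile.
- For a class that contains isentropic gas dynamics and the Saint-Venant equations we prove a converse, which differs from it by the constants and by a term of ninth order in the jumps.
- For the velocity, the necessary and the sufficient condition have exactly the same form. This holds for initial controls and for boundary controls.

As in [3], the constants in the two directions are different, and we do not determine their optimal values. All solutions have small total variation.

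The necessary condition starts from the spreading of characteristics, as in [18, 11]. The new step is to bound the past interactions by the final jumps, which we obtain from a superlinear inequality on nested triangles. For the converse we use merging waves to create prescribed rarefactions and we track fronts backward in time. Both devices appear in [17]. Here the shocks of the target itself do this work, and a marriage theorem distributes it among them.

The paper is organized as follows. Section 1 fixes the setting and Section 2 states the results. Section 3 contains estimates on front tracking solutions and the marriage lemma. The theorems are proved in Sections 4 and 5, and applied to gas dynamics in Section 6.

## 1. Preliminaries and setting of the problem

Let $f$ be smooth near $u^*\in\mathbb R^2$. Our standing assumption is the following.

**H1)** $Df$ has real eigenvalues $\lambda_1<\lambda_2$, and both fields are genuinely nonlinear.

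Throughout, $\{i,j\}=\{1,2\}$. We fix Riemann coordinates $w=(w_1,w_2)$ with $w(u^*)=0$, such that $w_j$ is constant along $i$-rarefaction curves and $\partial\lambda_i/\partial w_i>0$. States and profiles are written in these coordinates. The right state of the Lax $i$-shock with left state $w$ and strength $s>0$ is (see [10])
$$w-s\,\mathbf e_i-\psi_i(w,s)\,\mathbf e_j,\qquad \psi_i(w,s)=s^3\phi_i(w,s), \tag{1.1}$$
with $\phi_i$ smooth. For the sufficient conditions we also assume:

**H2)** $\phi_1(0,0)>0$ and $\phi_2(0,0)>0$.

This says that two weak shocks of one family produce a rarefaction of the other when they merge.

We write $[\varphi](y)=\varphi(y+)-\varphi(y-)$ and $\|\varphi\|=\sup|\varphi|+\operatorname{Tot.Var.}\varphi$. Under H2), with $\kappa=\frac12\min_i\phi_i(0,0)$, every small Lax shock of either family satisfies
$$[w_1]\le-\kappa\,|[w_2]|^3,\qquad [w_2]\le-\kappa\,|[w_1]|^3. \tag{1.2}$$

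The system has a strictly convex entropy near $u^*$ [19]. We use the following known results. The letters $C,c$ denote positive constants that depend only on the system.

**Theorem 1.1.** *Assume H1).*

(a) [8] *If $\|\bar u\|$ is small, the front tracking approximations of (0.1) converge to an entropy solution $S_t\bar u$, with $\|S_t\bar u\|\le C\|\bar u\|$. It depends continuously on $\bar u$ in $\mathbf L^1_{loc}$, with finite speed of propagation.*

(b) [15, 12] *Let $u$ be an entropy weak solution that is $\mathbf L^1_{loc}$-continuous in time, is constant near $x=\pm\infty$, and has $\sup_t\|u(t)\|$ small. Then $u(t)=S_tu(0)$.*

The attainable sets we consider are
$$\mathcal A(T,\delta)=\{S_T\bar u:\ \|\bar u\|\le\delta\},\qquad \mathcal V(T,\delta)=\Big\{\frac{\omega_1+\omega_2}2:\ \omega\in\mathcal A(T,\delta)\Big\}.$$
By Helly's theorem and (a), both are compact in $\mathbf L^1_{loc}$. In gas dynamics $\mathcal V(T,\delta)$ is the set of attainable velocities.

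## 2. Statement of the main results

For an interval $I=(a,b)$ set
$$I^+=(a,b+|I|),\qquad I^-=(a-|I|,b),\qquad 3I=I^-\cup I^+ .$$
For $\varphi\in BV$ define the *Oleĭnik excess* and the *cubic jump measure* by
$$\mathcal E_K(\varphi;I)=\Big(D\varphi-\frac K{|I|}\,dx\Big)^+(I),\qquad \mathcal J(\varphi;A)=\sum_{y\in A}|[\varphi](y)|^3 .$$
Here $(\cdot)^+$ is the positive part of a signed measure.

**Theorem 2.1.** *There are positive constants $\delta_0,k,K,C_0$, depending only on the system, such that the following holds for all $T>0$ and $0<\delta\le\delta_0$.*

(i) *Assume H1). Every $\omega\in\mathcal A(T,\delta)$ satisfies, for all intervals with $|I|\le T$,*
$$\begin{aligned}\mathcal E_K(\omega_1;I)&\le K\,\mathcal J(\omega_2;I^+)+K\,\mathcal J(\omega;3I)^3,\\ \mathcal E_K(\omega_2;I)&\le K\,\mathcal J(\omega_1;I^-)+K\,\mathcal J(\omega;3I)^3.\end{aligned}\tag{2.1}$$

(ii) *Assume H1), H2). Let $\|\omega\|\le\delta$, and let the jumps of $\omega$ be Lax shocks or, more generally, satisfy (1.2). Suppose that, for all intervals with $|I|\le T$,*
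$$\mathcal E_k(\omega_1;I)\le k\,\mathcal J(\omega_2;I^+),\qquad \mathcal E_k(\omega_2;I)\le k\,\mathcal J(\omega_1;I^-). \tag{2.2}$$
*Then $\omega\in\mathcal A(T,C_0\delta)$.*

**Remark 1.** The jumps of $S_t\bar u$ are Lax shocks for all but countably many $t$ [8, Ch. 10]. The last term in (2.1) cannot be removed, as Remark 2 shows. Some sign assumption is needed in (ii), because Oleĭnik's estimate holds without remainder for the systems of [9].

For the velocity the two conditions take the same form. Set
$$\mathcal O(T,K,\delta)=\big\{v:\ \|v\|\le\delta,\ \ \mathcal E_K(v;I)\le K\,\mathcal J(v;3I)\ \text{ whenever }|I|\le T\big\}.$$

**Theorem 2.2.** *Assume H1), H2). There are positive constants $\delta_0,k,K,C_0$, depending only on the system, such that for all $T>0$ and $0<\delta\le\delta_0$*
$$\mathcal O(T,k,\delta/C_0)\ \subseteq\ \mathcal V(T,\delta)\ \subseteq\ \mathcal O(T,K,C_0\delta). \tag{2.3}$$
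*In contrast, every $\varphi$ with $\|\varphi\|\le\delta/C_0$ equals $(\omega_2-\omega_1)/2$ for some $\omega\in\mathcal A(T,\delta)$.*

We turn to boundary controls. By a *solution of size $\delta$* on $(0,L)\times[0,T]$ we mean a function with $\|u(t)\|\le\delta$ for all $t$ which, on every trapezoid of determinacy, agrees with the solution of Theorem 1.1 issuing from the base. Its traces at $x=0,L$ are the controls.

**Theorem 2.3.** *Assume H1), H2), $\lambda_1(u^*)<0<\lambda_2(u^*)$ and $T>L/\min_i|\lambda_i(u^*)|$. For all sufficiently small $\delta$ the following holds.*

(i) *If $\omega$ is the final profile of a solution of size $\delta$, then $v=(\omega_1+\omega_2)/2$ satisfies $\mathcal E_K(v;I)\le K\mathcal J(v;3I)$ whenever $3I\subseteq(0,L)$.*

(ii) *Let $\|v\|\le\delta$, and suppose that $\mathcal E_k(v;I)\le k\mathcal J(v;3I)$ whenever $3I\subseteq(0,L)$. Then $v=(\omega_1+\om_2)/2$, where $\omega$ is the final profile of a solution of size $C\delta^{1/3}$ whose initial state is constant.*

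## 3. Structure of front tracking solutions and a technical lemma

Let $u(t)=S_t\bar u$ with $\|\bar u\|\le\delta$. Our estimates are local, so we may take $\bar u$ with compact support.

We use the front tracking algorithm of [8, Ch. 7], with accuracy $\nu$. Rarefaction fronts have strength $O(\nu)$, speeds are correct up to $O(\nu)$, and non-physical fronts have total strength $O(\nu)$. The signed strength $\sigma$ of an $i$-front is the jump of $w_i$ across it.

Fix $\Lambda\ge2$ such that all fronts have speed less than $\Lambda/2$ in modulus. A *space-like curve* is the graph $t=\gamma(x)$ of a piecewise affine function with $|\gamma'|\le1/\Lambda$. Along such a curve the approximations have variation at most $C\delta$. They converge there in $\mathbf L^1$ to the trace of $u$, because the normal flux $u-\gamma'f(u)$ determines $u$.

**Restarting on a triangle.** For $0<r\le T$ let
$$R_r=\{(x,t):\ T-r+|x|/\Lambda\le t\le T\},$$
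and let $\Gamma_r$ be its lower boundary. Sample the trace of $u$ on $\Gamma_r$, end points excluded, on a grid of mesh at most $\nu$. Starting the algorithm from these data gives approximations $u^\nu$ on $R_r$.

Any limit of the $u^\nu$, extended by $u$ outside $R_r$, is an entropy solution of small variation, since the traces on $\Gamma_r$ agree. By Theorem 1.1(b), $u^\nu\to u$. The purpose of restarting is that the initial fronts reflect the waves of the exact solution.

To each interaction we attach two numbers $q_1,q_2$:
$$q_i=\begin{cases}|\sigma'\sigma''|\,(|\sigma'|+|\sigma''|)&\text{if two $i$-fronts }\sigma',\sigma''\text{ meet},\\ |\sigma_i|^3|\sigma_j|&\text{if an $i$-front $\sigma_i$ meets a $j$-front }\sigma_j,\\ 0&\text{otherwise.}\end{cases}$$
Let $p_i$ be the modulus of the difference between the outgoing and the incoming signed $i$-strength. Then
$$p_i\le C\,(q_j+q_i^3). \tag{3.1}$$
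For two $j$-fronts this is the usual cubic estimate. In the other two cases, $p_i$ equals the change of the jump of $w_i$ carried by the $j$-waves, which we estimate by (1.1):

- When two $i$-fronts meet, the new $j$-wave has strength $O(q_i)$, so $p_i=O(q_i^3)$.
- At a crossing, the left state of the $j$-front changes by $O(|\sigma_i|)$ and its strength by $O(|\sigma_i\sigma_j|)$, so $p_i=O(|\sigma_i||\sigma_j|^3)$.

Define
$$Y^\nu(r)=\sum_{\text{fronts issuing from }\Gamma_r}|\sigma|^3+\sum_{\text{interactions in }R_r}(q_1+q_2).$$
Glimm's estimates give $Y^\nu(r)\le C\delta^3$. For each $r$ we fix a sequence $\nu\to0$ along which $Y^\nu(r)$ converges, and we call the limit $Y(r)$.

At an interaction, $\sum|\sigma|^3$ increases by at most $C(q_1+q_2)$. Hence, for every space-like curve $\gamma$ in $R_r$,
$$\sum_{\text{fronts crossing }\gamma}|\sigma|^3\le C\,Y^\nu(r). \tag{3.2}$$
Such sums always range over physical fronts.

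**Strips.** A backward $i$-characteristic of $u^\nu$ is a polygonal line traced down to $\Gamma_r$. It has slope $\lambda_i(u^\nu)$ where $u^\nu$ is constant, and it crosses the fronts of the other families. When it would cross an $i$-front, it runs along that front instead, and is regarded as staying on the side from which it came.

By the Lax inequalities, this last case occurs only if the speed of the front is within $O(\nu)$ of $\lambda_i$ on that side. So the slope is always $\lambda_i(u^\nu)+O(\nu)$, and no $i$-front crosses the line. Finitely many such lines can be traced so that they keep their order.

The $i$-characteristics from the ends of a space-like arc bound an *$i$-strip* $S$. The arc is its *top*, and $S\cap\Gamma_r$ is its *base*. Lengths of arcs are measured in the variable $x$. We use four quantities:

- $m_S$ is the signed strength of the $i$-fronts that cross the top.
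- $e_S$ is the sum of $p_i$ over the interactions in $S$. A newly created fan is shared among the strips that receive its fronts.
- $n_S$ is $e_S$ plus the total absolute strength of the $i$-fronts of $S$ that issue from the base.
- $g_S(t)$ is the sum of $|\sigma|^3$ over the $i$-fronts of $S$ at time $t$.

On the base and on each horizontal section joining the two sides, the signed $i$-strength differs from $m_S$ by at most $e_S$. The absolute $i$-strength on any section is at most $n_S$. For $i$-strips with disjoint tops on one curve, (3.1) and (3.2) give
$$\sum_Se_S\le CY^\nu(r),\qquad\sum_Sg_S(t)\le CY^\nu(r). \tag{3.3}$$

**Lemma 3.1.** *For every $i$-strip $S$ one has $g_S\le n_S^3$ and*
$$\sum_{i\text{-fronts of }S\text{ issuing from the base}}|\sigma|^3+\sum_{\text{interactions in }S}q_i\le Cn_S^3. \tag{3.4}$$
*Suppose that for $t\in[t_0,t_1]$ the horizontal section of $S$ joins its two sides, and let $z(t)$ be its length. Then*
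$$(m_S-e_S)(t_1-t_0)\le Cz(t_1)+C\int_{t_0}^{t_1}(g_S+\nu)\,dt, \tag{3.5}$$
$$\max_{[t_0,t_1]}z\le2z(t_1)+C\int_{t_0}^{t_1}\big(|m_S|+e_S+g_S+\nu\big)\,dt. \tag{3.6}$$

*Proof.* **1.** Consider the potential $\sum|\sigma_\alpha\sigma_\beta|$ over pairs of distinct $i$-fronts of $S$. It is at most $n_S^2$ on the base. It drops by $|\sigma'\sigma''|$ when two of these fronts meet, and its total increase is at most $Cn_Se_S$. Hence $\sum|\sigma'\sigma''|\le Cn_S^2$.

Apply the same argument to approaching pairs formed by an $i$-front of $S$ and any $j$-front. It gives $\sum|\sigma_i\sigma_j|\le C\delta n_S$ for the crossings in $S$. Every $i$-front of $S$ has strength at most $n_S$, so (3.4) and $g_S\le n_S^3$ follow.

**2.** On the section at time $t$, let $M(t)$ be the signed $i$-strength and $V(t)$ the absolute $j$-strength. By (1.1), across the section $w_i$ changes by $M+O(V+\nu)$, and $w_j$ changes by $O(V+g_S+\nu)$. Genuine nonlinearity gives
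$$\dot z=\alpha(t)M+O(V+g_S+\nu),\qquad c\le\alpha(t)\le C. \tag{3.7}$$
The $j$-fronts cross every horizontal translate of the left side of $S$ transversally, with total strength at most $C\delta$. Integrating over the translates, we get
$$\int_{t_0}^{t_1}V\,dt\le C\delta\max_{[t_0,t_1]}z. \tag{3.8}$$
Integrate (3.7) from a time at which $z$ is maximal up to $t_1$. For small $\delta$ this gives (3.6).

For (3.5) we may assume $m_S>e_S$. Then $M>0$, and the same integration gives $\max z\le2z(t_1)+C\int(g_S+\nu)$. Integrating (3.7) over all of $[t_0,t_1]$ now yields (3.5). ∎

The next lemma distributes a rarefaction among the jumps.

**Lemma 3.2.** *For every $c_0>0$ there is $k>0$ with the following property. Let $g\ge0$ be integrable, and let $J\ge0$ be a finite purely atomic measure. Let $I^*$ stand for one of $I^+$, $I^-$, $3I$, and assume that*
$$\int_I\big(g-k/|I|\big)^+dx\le k\,J(I^*)\qquad\text{whenever }|I|\le T. \tag{3.9}$$
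*Then for every $\varepsilon>0$ there are a finite set $F$ of atoms of $J$ and nonnegative functions $g^\circ$ and $g^y$, $y\in F$, such that*
$$g^\circ+\sum_yg^y\le g,\qquad\int\Big(g-g^\circ-\sum_yg^y\Big)\le\varepsilon,$$
$$Tg^\circ(x)+\sum_y|x-y|\,g^y(x)\le c_0,\qquad\int g^y\le c_0J(\{y\}). \tag{3.10}$$
*Moreover, $g^y$ vanishes for $x>y$ if $I^*=I^+$, and for $x<y$ if $I^*=I^-$.*

*Proof.* By symmetry it suffices to treat $3I$ and $I^+$. Let $G=\{g>c_0/T\}$ and $g^\circ=g\,\mathbf 1_{\mathbb R\setminus G}$. For $x\in G$ define the window
$$W(x)=\{y:\ |y-x|<c_0/g(x)\},$$
intersected with $\{y>x\}$ in the case $I^+$.

**1.** We claim that, for every open set $O$,
$$\int_{\{x\in G:\ W(x)\subseteq O\}}g\le c_0J(O). \tag{3.11}$$
Windows are connected, so we may assume that $O$ is an interval. Put $d(x)=\min\{T,\operatorname{dist}(x,\partial O)\}$ in the case $3I$, and $d(x)=\min\{T,\sup O-x\}$ in the case $I^+$.

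Since $d$ is 1-Lipschitz, $O$ can be split into intervals $I_n$ on which $d/16\le|I_n|\le d/4$. The intervals $I_n^*$ lie in $O$ and have bounded overlap. If $x\in G\cap I_n$ and $W(x)\subseteq O$, then $g(x)\ge c_0/d(x)\ge2k/|I_n|$, provided $k\le c_0/32$. By (3.9), the left side of (3.11) is at most $2k\sum_nJ(I_n^*)\le CkJ(O)$. This proves the claim for small $k$.

**2.** Choose a finite set $F$ of atoms with $c_0J(\mathbb R\setminus F)\le\varepsilon$. Divide $G$ into finitely many classes according to the set $W(x)\cap F$. We try to send the $g$-mass of each class to the points of this set, giving the point $y$ capacity $c_0J(\{y\})$.

Take any union of classes, and let $O$ be the union of their windows. By (3.11), their mass exceeds the capacity of $O\cap F$ by at most $\varepsilon$. The max-flow min-cut theorem then gives an assignment of all the mass except at most $\varepsilon$. Splitting $g$ on each class in the corresponding proportions defines the $g^y$. The bounds (3.10) follow from the definition of the windows and of the capacities. ∎

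## 4. Proof of Theorem 2.1

### 4.1. Proof of (i)

Let $\omega=u(T)$. After a translation, $I=(-\Lambda\rho,\Lambda\rho)$ is the top of $R_\rho$, and $2\rho\le T$. We only use the solution on $R_{2\rho}$, whose top we denote by $2I$. Put $J=\mathcal J(\omega;2I)$. In Steps 1 and 2 we assume $\rho\le r<r+h\le2\rho$.

On the curves considered below we pass to a subsequence along which $u^\nu$ converges pointwise. End points of arcs are then chosen among the continuity points of the trace of $u$ at which the limit equals this trace. Almost every point has these properties.

**Step 1.** *For every space-like curve $\gamma$ in $R_r$,*
$$\Big(Dw_i(u|_\gamma)-\frac Ch\,dx\Big)^+(\gamma)\le C\,\frac\rho h\,Y(r+h). \tag{4.1}$$

Take finitely many disjoint arcs of $\gamma$. After subdividing, we may assume that they are much shorter than $h$. Consider the corresponding $i$-strips of the approximations started on $\Gamma_{r+h}$.

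Let $t_1$ be the lowest time on the top of such a strip $S$. Both sides are defined on $[t_1-h/4,t_1]$, and $z(t_1)\le C|\mathrm{top}\,S|$. By (3.5),
$$m_S\le\frac Ch|\mathrm{top}\,S|+e_S+\frac Ch\int g_S\,dt+C\nu.$$
The increment of $w_i(u^\nu)$ along the top differs from $m_S$ by at most $C\nu+C\sum|\sigma|^3$, where the sum is over the $j$-fronts crossing the top.

Sum over the strips, use (3.2) and (3.3), and let $\nu\to0$. All time integrals range over an interval of length at most $2\rho$. Taking the supremum over the families of arcs gives (4.1).

**Step 2.** *There is a constant $C_1$ such that*
$$Y(r)\le C_1\Big(\frac\rho h\Big)^3\big(J+Y(r)^3+Y(r+h)^3\big). \tag{4.2}$$

We now use the approximations started on $\Gamma_r$. Fix a fine partition of the top of $R_r$. For each $i$, it divides $R_r$ into $i$-strips $S$ with tops $I_S$. Our aim is to estimate $n_S$.

First let $S$ be a strip other than the two extreme ones, and put
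$$a_S=|D\omega_i(I_S)|+|I_S|/\rho.$$
Let $t_0$ be the later of the times at which the sides of $S$ reach $\Gamma_r$. By transversality, the base $B_S$ has length at most $Cz(t_0)$. Hence (3.6) gives
$$|B_S|\le C|I_S|+C\rho\,(|m_S|+e_S+\nu)+C\int g_S\,dt. \tag{4.3}$$

Next apply (4.1) with $\gamma=\Gamma_r$. At a grid point, the initial $i$-strength equals the increment of $w_i(u|_{\Gamma_r})$ over one cell, up to $C$ times the cube of the $j$-shock issuing there. So the positive $i$-fronts of $S$ issuing from the base have total strength
$$P_S\le\frac Ch\big(|B_S|+\nu\big)+\varepsilon_S,\qquad\text{where}\quad\sum_S\varepsilon_S\le C\frac\rho hY(r+h)+CY^\nu(r). \tag{4.4}$$
If an initial fan is divided among several strips, its contribution to the $\varepsilon_S\ge0$ is divided in proportion.

The signed strength on the base differs from $m_S$ by at most $e_S$. Therefore
$$n_S\le2P_S+|m_S|+2e_S.$$
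As $\nu\to0$, we also have $|m_S|\le|D\omega_i(I_S)|+C\sum|\sigma|^3+o(1)$, with the sum over the $j$-fronts crossing $I_S$. Combining these two bounds with (4.3), (4.4), (3.2) and (3.3), we obtain numbers $b_S\ge0$ such that
$$n_S\le C\frac\rho h\,(a_S+b_S),\qquad\limsup_{\nu\to0}\sum_Sb_S\le C\big(Y(r)+Y(r+h)\big). \tag{4.5}$$

The base of an extreme strip lies in an arc of length $C|I_S|$ at one end of $\Gamma_r$. So (4.5) also holds for such a strip, if $a_S$ denotes the variation of the trace on this open arc. This variation tends to zero with the mesh of the partition.

Sum (3.4) over the strips of both families. We get
$$Y^\nu(r)\le C\Big(\frac\rho h\Big)^3\Big(\sum_Sa_S^3+\Big(\sum_Sb_S\Big)^3\Big).$$
Let $\nu\to0$, and then let the mesh tend to zero. Since $\omega\in BV$, the sum $\sum_Sa_S^3$ converges to the sum of the cubes of the jumps of $\omega_1,\omega_2$ on the open top of $R_r$. This proves (4.2).

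**Step 3.** *There is a constant $C_2$ such that*
$$Y(r)\le C_2J\qquad\text{for }\rho\le r\le3\rho/2. \tag{4.6}$$

Suppose that $Y(r_0)>C_2J$ for some $r_0$ in this range. Define recursively
$$Y_n=Y(r_n),\qquad\Big(\frac{h_n}\rho\Big)^3=C_1\Big(\frac J{Y_n}+9Y_n^2\Big),\qquad r_{n+1}=r_n+h_n.$$
As long as $r_{n+1}\le2\rho$, inequality (4.2) reads
$$J+9Y_n^3\le J+Y_n^3+Y_{n+1}^3,$$
so $Y_{n+1}\ge2Y_n$. We also know that $Y_n\le C\delta^3$. Hence the partial sums of the $h_n$ are bounded by two geometric series:
$$\sum_n\frac{h_n}\rho\le C\sum_n\Big(\big(J/Y_n\big)^{1/3}+Y_n^{2/3}\Big)\le C\big(C_2^{-1/3}+\delta^2\big).$$
For $C_2$ large and $\delta_0$ small, the right side is less than $1/2$. By induction, the recursion never leaves $[\rho,2\rho]$. Then $Y_n\to\infty$, which is a contradiction.

**Step 4.** It remains to identify the family and the side of the relevant jumps. We prove the first inequality in (2.1); the second is symmetric.

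Take $r=5\rho/4$ and $h=\rho/4$. Let $E$ be a finite union of intervals compactly contained in $I$. Use a partition as in Step 2 that contains the end points of $E$. By (4.5) and (4.6),
$$n_S\le C(a_S+b_S),\qquad\limsup_{\nu\to0}\sum_Sb_S\le CJ.$$
Below, $o(1)$ denotes terms that vanish when first $\nu\to0$ and then the mesh tends to zero.

Let $\mathscr S$ be the set of 1-strips with $I_S\subseteq E$ and $d_S:=D\omega_1(I_S)>0$. Let $\mathscr S'$ be the set of 2-strips whose top lies to the right of $\inf E$. Then
$$N:=\sum_{S\in\mathscr S'}n_S^3\le C\mathcal J(\omega_2;I^+)+CJ^3+o(1).$$

The backward 2-characteristic from $(\inf E,T)$ lies to the left of the backward 1-characteristic from that point. So every 2-front that meets a strip of $\mathscr S$ belongs to a strip of $\mathscr S'$. By (3.1), (3.4) and (4.6),
$$\sum_{S\in\mathscr S}e_S\le CN+CJ^3+o(1).$$

The sides of the strips of $\mathscr S$ are defined on $[T-\rho/16,T]$. Apply (3.5) on this interval, with
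$$g_S\le n_S^3\le C\big(d_S^3+(|I_S|/\rho)^3+b_S^3\big).$$
The 2-fronts crossing the tops contribute at most $CN$ to $\sum d_S$. Therefore
$$\sum_{\mathscr S}d_S\le\frac C\rho|E|+C\mathcal J(\omega_2;I^+)+CJ^3+C\sum_{\mathscr S}d_S^3+o(1).$$
Since $d_S\le C\delta$, the last sum can be absorbed on the left. Finally, $D\omega_1(E)\le\sum_{\mathscr S}d_S$. Taking the supremum over $E$ proves (2.1). ∎

### 4.2. Proof of (ii)

We first treat profiles whose rarefactions have already been assigned to finitely many jumps.

**Proposition 4.1.** *Assume H1), H2). There is $c_0>0$ such that the following holds for small $\delta$. Let $F$ be a finite set of jumps of $\omega$ that satisfy (1.2). Suppose that*
$$D\omega_i=\Big(g_i^\circ+\sum_{y\in F}g_i^y\Big)dx-\mu_i,\qquad i=1,2,$$
*where the functions $g_i^\circ,g_i^y$ and the measures $\mu_i$ are nonnegative, and where their total mass and $\sup|\omega|$ are at most $\delta$. Suppose also that $g_1^y=0$ for $x>y$, that $g_2^y=0$ for $x<y$, and that*
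$$Tg_i^\circ(x)+\sum_y|x-y|\,g_i^y(x)\le c_0,\qquad\int g_i^y\le c_0\,|[\omega_j](y)|^3. \tag{4.7}$$
*Then $\omega\in\mathcal A(T,C\delta)$.*

*Proof.* Since $\mathcal A(T,C\delta)$ is closed, we may assume that all the functions and measures in the decomposition have compact support. We build piecewise constant approximations backward in time, and write $\tau=T-t$. There are two kinds of fronts.

- *Shocks* are exact Lax shocks, and travel with the Rankine–Hugoniot speed.
- *Small $i$-fronts* change only $w_i$, by an amount $\sigma$, and travel with the speed $\lambda_i$ of their left state. They are rarefactions if $\sigma>0$ and compressions if $\sigma<0$. We allow $\sigma=0$.

**1. Approximation of the target.** To each $y\in F$ we associate a 1-shock and a 2-shock, with strengths $s_i=\theta|[\omega_i](y)|$. By (1.1) and (1.2), we can fix $\theta>0$, depending only on the system, so that
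$$s_i+\psi_j(w,s_j)\le|[\omega_i](y)|=\mu_i(\{y\})\qquad\text{for all small }w. \tag{4.8}$$

Cover the supports by cells $[x_l,x_{l+1})$ of length between $\eta/2$ and $\eta$, with the points of $F$ among the nodes. In each cell we place the following fronts, at distinct points.

- The first half contains the two shocks associated with $x_l$, if $x_l\in F$. It also contains compression fronts of strength at most $\eta$.
- The second half contains one $i$-rarefaction front for each of the functions $g_i^\circ,g_i^y$. Its strength is the integral of that function over the cell.

By (4.8), the compressions can be chosen so that the total increment of $w_i$ across each cell is $D\omega_i([x_l,x_{l+1}))$. The resulting profiles converge to $\omega$ in $\mathbf L^1$ as $\eta\to0$.

A rarefaction front coming from $g_i^y$ is *assigned* to the $j$-shock associated with $y$. By the support conditions, the two approach each other as $\tau$ increases. They meet within a time $\ell=C(\operatorname{dist}(y,\text{cell})+\eta)$. For a front coming from $g_i^\circ$ we set $\ell=T$.

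By (4.7), the sum of $\sigma\ell$ over the rarefaction fronts of one cell is at most $C(c_0+\delta)\eta$. We can therefore leave, to the right of each rarefaction front, an interval free of fronts with length at least
$$M\sigma\ell,\qquad M=c/(c_0+\delta). \tag{4.9}$$

**2. Crossings.** Suppose that a 1-front and a 2-front meet as $\tau$ increases, and that neither is assigned to the other. We continue them as fronts of the same kinds, in the reverse order and with the same outer states.

The implicit function theorem determines the new strengths. As in (3.1), the strength of a front is multiplied by $1+O(s^3)$ when it crosses a shock of strength $s$. It is unchanged when it crosses a small front.

Now suppose that an $i$-rarefaction $\sigma$ meets the $j$-shock $s$ to which it is assigned. Let $w$ be the outer left state and $\tilde w$ the left state of the shock, so that $|\tilde w-w|\le\sigma$. Define $s'$ by
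$$\psi_j(w,s')=\psi_j(\tilde w,s)-\sigma. \tag{4.10}$$
The right side equals $\psi_j(w,s)-\sigma(1+O(s^3))$. By H2), if $\sigma\le cs^3$, there is a solution with
$$0<s'<s,\qquad s^3-s'^3\le C\sigma. \tag{4.11}$$
We continue the solution with a $j$-shock $s'$, a $j$-compression $-(s-s')$ on its right, and an $i$-front of strength zero. By (4.10) the outer states match. In forward time, the compression merges with the shock and creates the required rarefaction.

**3. Bounds on the strengths.** Assume for now that fronts of one family have not met. Each assigned rarefaction produces at most one new front, and each pair of fronts crosses at most once. So the number of fronts and crossings is finite.

Along each front, the product of the factors $1+O(s^3)$ is $1+O(\delta^3)$. The compressions released by a shock have total strength at most twice its strength $s_0$ at $\tau=0$. Hence the sum over all fronts of their maximal strengths is at most $C\delta$.

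By (4.7) and (4.11), each shock satisfies
$$s^3\ge\tfrac12s_0^3-Cc_0\theta^{-3}s_0^3\ge\tfrac14s_0^3$$
if $c_0$ is small. In particular, (4.10) can always be solved.

**4. Fronts of one family never meet.** Let $z(\tau)$ be the gap between two adjacent $i$-fronts. When a shock releases a compression, the gap on the right of the shock is continued as the gap on the right of that compression. A new gap appears between the two, and it opens with positive speed by the Lax inequalities.

The speed of the front on the right of a gap is at most $\lambda_i$ of its left state. The speed of the front on the left, of signed strength $\sigma(\tau)$, is at least $\lambda_i$ of its right state minus $C\sigma^+(\tau)$. These two states are separated only by $j$-fronts, whose total strength we call $V(\tau)$. Thus
$$\frac{dz}{d\tau}\ge-C\sigma^+-CV.$$
Estimate (3.8) holds here for the same reason as before. Integrating from a time at which $z$ was maximal, we obtain
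$$z(\tau)\ge\frac12\max_{\tau'\le\tau}z(\tau')-C\int\sigma^+d\tau'.$$

The integral vanishes unless the left front is one of the original rarefactions. In that case it is at most $2\sigma(0)\ell$, while $z(0)\ge M\sigma(0)\ell$ by (4.9). For small $c_0$ and $\delta$, every gap therefore stays positive, and the construction continues up to $\tau=T$.

**5. Convergence.** Let $\eta\to0$. The largest rarefaction front tends to zero, because the functions $g_i^\circ,g_i^y$ are integrable. The released compressions have strength at most $C\sigma/s_0^2$, so they also tend to zero, since $F$ is finite.

A small front violates the Rankine–Hugoniot and entropy relations by $O(\sigma^2)$. The total error therefore vanishes in the limit. By Helly's theorem, a subsequence converges to an entropy solution with $\|u(t)\|\le C\delta$ and $u(T)=\omega$. By Theorem 1.1(b), $\omega=S_Tu(0)$. ∎

Now let $\omega$ satisfy the assumptions of Theorem 2.1(ii). The covering used in Step 1 of Lemma 3.2 shows that the singular part of $(D\omega_i)^+$ is bounded by $Ck\,\mathcal J(\omega;\cdot)$. It is therefore purely atomic. By (1.2) there are no upward jumps, so $(D\omega_i)^+=g_i\,dx$.

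Apply Lemma 3.2 to $g_1$ with $J=\mathcal J(\omega_2;\cdot)$ and $I^*=I^+$. Apply it to $g_2$ with $J=\mathcal J(\omega_1;\cdot)$ and $I^*=I^-$. Removing the leftover parts of $g_1,g_2$ changes $\omega$ uniformly by at most $2\varepsilon$, and does not change its jumps.

The modified profile satisfies the assumptions of Proposition 4.1, with $C\delta$ in place of $\delta$. Letting $\varepsilon\to0$ and using the closedness of $\mathcal A(T,C_0\delta)$ completes the proof. ∎

**Remark 2.** The last term in (2.1) is needed under H2). Let $\omega$ consist of a 1-rarefaction in $(-\varepsilon,0)$, with slope $c/\varepsilon$ and total strength $m$, followed by $N$ 1-shocks of strength $s$ in $(0,\varepsilon)$. Assume that $Ns$ is small.

In the construction above, place one 2-shock at the last jump and keep the other jumps as 1-shocks. Change one rule: when the 2-shock meets one of these 1-shocks, it takes over the whole drop of $w_2$, and the 1-shock is replaced by a fan of compressions. No rarefaction is created, so Step 4 is unaffected.

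The 2-shock reaches a strength of order $Ns^3$. It can then absorb the whole rarefaction if $m=c(Ns^3)^3$, so $\omega$ is attainable. For $\varepsilon\ll T$, the excess on $(-T/2,T/2)$ is at least $m/2$, which is of order $N^3s^9$. On the other hand, $\mathcal J(\omega_2;\mathbb R)\le CNs^9$.

## 5. Proof of Theorems 2.2 and 2.3

**Step 1: the second inclusion in (2.3).** Let $\omega\in\mathcal A(T,\delta)$ and $v=(\omega_1+\omega_2)/2$. Shrinking $I$ to a point in (2.1) gives $[\omega_i]^+\le C|[\omega]|^3$ at every jump. For small $\delta$ it follows that $|[\omega]|\le C|[v]|$. Adding the two inequalities in (2.1), we obtain
$$\mathcal E_K(v;I)\le C\mathcal J(\omega;3I)\le C\mathcal J(v;3I).$$
It remains to enlarge $K$.

**Step 2: the first inclusion in (2.3).** Let $v\in\mathcal O(T,k,\delta/C_0)$. As in Section 4.2, the singular part of $(Dv)^+$ is bounded by $Ck\,\mathcal J(v;\cdot)$. An upward jump would satisfy $[v]\le Ck[v]^3$, which is impossible for small $\delta$. Hence $Dv=g\,dx-\mu$, with $g\,dx=(Dv)^+$ and $\mu=(Dv)^-$.

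Apply Lemma 3.2 with $J=\mathcal J(v;\cdot)$, $I^*=3I$, and $c_0/2$ in place of $c_0$. Define $\omega^\varepsilon$ by $\omega_i^\varepsilon(-\infty)=v(-\infty)$ and
$$D\omega_1^\varepsilon=\Big(g^\circ+2\sum_yg^y\mathbf 1_{\{x<y\}}\Big)dx-\mu,\qquad D\omega_2^\varepsilon=\Big(g^\circ+2\sum_yg^y\mathbf 1_{\{x>y\}}\Big)dx-\mu.$$
Thus a piece of rarefaction is given to the first family if its jump lies on its right, and to the second family otherwise.

At every jump $[\omega_1^\varepsilon]=[\omega_2^\varepsilon]=[v]<0$, so (1.2) holds. By Proposition 4.1, $\omega^\varepsilon\in\mathcal A(T,\delta)$ if $C_0$ is large. Since $(\omega_1^\varepsilon+\omega_2^\varepsilon)/2\to v$ uniformly and $\mathcal V(T,\delta)$ is closed, we get $v\in\mathcal V(T,\delta)$.

For the last assertion of Theorem 2.2, take $D\omega_1=-2(D\varphi)^+$ and $D\omega_2=-2(D\varphi)^-$, and apply Proposition 4.1 with $F=\emptyset$.

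**Step 3: Theorem 2.3(i).** If $3I\subseteq(0,L)$, then $|I|/\Lambda<T$. The triangle $R_{2\rho}$ of Section 4.1 lies in the trapezoid of determinacy with base $3I\times\{T-|I|/\Lambda\}$. That section uses the solution only on this triangle. So (2.1) holds for such intervals, and we conclude as in Step 1.

**Step 4: Theorem 2.3(ii).** Extend $v$ by constants outside $[0,L]$, with downward jumps of size $(\delta/k)^{1/3}$ at $0$ and $L$. If $3I$ contains $0$ or $L$, then $\mathcal E_k(v;I)\le\delta\le k\mathcal J(v;3I)$. Hence the extension satisfies the inequality on every bounded interval.

We may therefore apply Lemma 3.2 with an arbitrarily large time in place of $T$. This makes $\int g^\circ$ as small as we wish, and we discard $g^\circ$. Now proceed as in Step 2.

In Proposition 4.1 all fronts start within $O(\eta)$ of $[0,L]$, and a new front is always released by a shock of its own family. As $\tau$ increases, the 1-fronts move to the right and the 2-fronts move to the left. Their speeds are at least $\min_i|\lambda_i(u^*)|-C\delta^{1/3}$ in modulus. For small $\delta$, none is left in $[0,L]$ at $\tau=T$.

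So the initial data are constant on $(0,L)$. This property passes to the limits $\eta\to0$ and $\varepsilon\to0$, and the restriction of the limit solution to $(0,L)$ proves the theorem. ∎

## 6. Some applications in gas dynamics

Consider the equations of isentropic gas dynamics in Lagrangian coordinates,
$$\vartheta_t-v_x=0,\qquad v_t+p(\vartheta)_x=0,\qquad p'<0<p'',$$
near a state $(\vartheta^*,0)$. Here $\vartheta$ is the specific volume and $v$ the velocity. With $a=\sqrt{-p'}$ and $\Phi(\vartheta)=\int_\vartheta^{\vartheta^*}a$, Riemann coordinates are
$$w_1=v-\Phi,\qquad w_2=v+\Phi.$$
Across a shock with $\Delta=|[\vartheta]|$, the Rankine–Hugoniot relations give
$$[v]^2-[\Phi]^2=\Delta\int a^2-\Big(\int a\Big)^2=\frac{(a')^2}{12}\,\Delta^4+O(\Delta^5),$$
where the integrals are taken between the two specific volumes. Since $[v]<0$ on Lax shocks, we have $\psi_i=|[v]|-|[\Phi]|\ge c\Delta^3$. Hence H2) holds.

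The Eulerian form of the equations has the same Riemann coordinates and shock curves. So H1) and H2) also hold for it, and in particular for the Saint-Venant system.

**Attainable densities and velocities.** By Theorem 2.2, every density profile of small variation near the reference state is attainable, at any prescribed time. Up to constants, a velocity profile is attainable exactly when $\mathcal E_K(v;I)\le K\mathcal J(v;3I)$ for $|I|\le T$. A weak shock dissipates energy at a rate comparable to $|[v]|^3$. The condition thus says that expansion beyond Oleĭnik's bound is limited by the energy dissipation rate of the nearby shocks. Theorem 2.3 gives the same answer for a gas in a tube driven by two pistons.

**Regularity at a fixed time.** Let $d(x)$ be the distance from $x$ to the set of jumps of $u(T)$. Applying (2.1) to intervals for which $3I$ contains no jump gives, for every $T>0$,
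$$Dw_i(u(T))\le\frac{C}{\min\{d(x),T\}}\,dx\qquad\text{on }\{d>0\}.$$
This rate is optimal. Take a single 2-shock of strength $s$ at the origin. On its left let $\omega_2$ be constant and let $D\omega_1=g\,dx$, where
$$g(x)=\frac{c_0}{|x|}\quad\text{on}\quad\bigcup_{n\ge n_0}\big(-2^{-n}(1+n^{-2}),\,-2^{-n}\big),$$
and $g=0$ elsewhere. For large $n_0$ we have $\int g\le c_0s^3$, so by Proposition 4.1 this profile is attainable at every time $T$. It has only one jump, yet the positive part of its velocity gradient belongs to no space $\mathbf L^p_{loc}$ with $p>1$.
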